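\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem*{notation}{Notation}

\newcommand{\IC}{\mathrm{IC}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the Number of Messages Needed to Approach Information Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties observe correlated sources $X$ and $Y$ and exchange messages until both know $f(X,Y)$. The least information they must reveal to each other, the information complexity of $f$, is in general approached only as the number of messages grows. How many messages bring them within $\varepsilon$ of it?

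For alphabets of size $m$, Braverman and Schneider proved the bound $(m/\varepsilon)^{O(m^2)}$ and asked whether an exponential dependence on the alphabets is necessary. We show that $m/\varepsilon$ messages suffice, up to logarithmic factors, and that the exponent of $m$ cannot be lowered. We deduce that, for every function and every source, the communication needed to compute $n$ independent instances differs from $n$ times the information complexity by $O(\sqrt n\log^2 n)$. The exponent $1/2$ is optimal.

The proof uses the fact that the correctness of a protocol depends only on the support sets of its transcripts. Each transcript can therefore be replaced by many slightly reweighted copies with the same support.
\end{abstract}

\section{Introduction}

Alice observes $X$, Bob observes $Y$, and they take turns sending messages until both know $f(X,Y)$. Let $\IC_r$ be the least information they must reveal to each other when $r$ messages are allowed, and let $\IC$ be its limit as $r$ grows. We study the speed of this convergence.

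Interactive source coding with a fixed number of messages goes back to Kaspi \cite{Kas}. For function computation, the optimal rates were found by Orlitsky and Roche \cite{OR} for one and two messages, and by Ma and Ishwar \cite{MI1} for any fixed number. Ma and Ishwar \cite{MI2} also described the limit through the least separately concave majorant of an explicit function. Braverman and Rao \cite{BR} showed that information complexity equals amortized communication complexity when interaction is unrestricted.

These results do not say how many messages are needed. Braverman, Garg, Pankratov, and Weinstein \cite{BGPW} showed that for the AND of two bits, under suitable distributions, $\IC_r-\IC$ is of order $r^{-2}$. Hence the limit need not be attained. To our knowledge, the best general bound is due to Braverman and Schneider \cite{BS}: if the table of $f$ has $N$ entries, then $(N/\varepsilon)^{O(N)}$ messages give $\IC_r\le\IC+\varepsilon$. They asked for the true rate, and in particular whether the exponential dependence on $N$ is necessary.

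A related problem is the speed at which the communication for $n$ instances approaches $n\,\IC$. For one message (the Wyner--Ziv problem), second-order asymptotics are given in recent work of Li and Li \cite{LL} and of Zhou \cite{Zhou}. With interaction, Tyagi \emph{et al.} \cite{TVVW} found the second-order term for simulating a \emph{given} protocol, and Tyagi and Watanabe \cite{TW} proved a strong converse for computing a function. For a general function, combining \cite{BR} with \cite{BS} bounds the excess over $n\,\IC$ only by a power of $n$ whose exponent tends to one as $N$ grows.

In this paper we first prove that $\IC_r-\IC=O(m\log m\cdot\log r/r)$ for all functions and all sources on alphabets of size $m$. Polynomially many messages thus always suffice. We then show that $m^{1-o(1)}$ messages can be necessary, where $o(1)$ vanishes with $\varepsilon$. Finally, we show that the excess communication for $n$ instances is $O(\sqrt n\log^2n)$, which is optimal up to the logarithms. We do not determine the optimal exponent of $1/\varepsilon$ for fixed alphabets. By \cite{BGPW} and our bound it lies between $1/2$ and $1$.

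Our argument has a parallel in an observation of Sefidgaran and Tchamkerten \cite{ST} on computing with two non-interacting transmitters. Whether the messages determine the function depends only on their support sets, which must be independent sets of suitable characteristic graphs. The rates, however, depend on the conditional probabilities, so it can pay to use a \emph{multiset} of messages that share one support. We use a similar freedom to save interaction. Replacing each transcript by randomly reweighted copies preserves correctness and changes the information only to second order. It also smooths the optimal $r$-message value, and after a small correction the smoothed value bounds all protocols. Smoothing an approximate solution in order to obtain a convergence rate is a method of Krylov \cite{Kry} for Bellman equations; see also \cite{BJ}.

Section~\ref{sec:problem} gives the definitions and describes protocols through their support sets and weights. The theorems are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:analysis}. Two auxiliary lemmas are in the Appendix.

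\section{Problem Statement and Preliminaries}\label{sec:problem}

An \emph{instance} consists of finite sets $\mathcal X$ and $\mathcal Y$, a distribution $\mu$ of $(X,Y)$, a function $f$ on $\mathcal X\times\mathcal Y$, and a set $\mathcal D\supseteq\supp\mu$ of inputs on which the answer must be correct. Both $\mathcal D=\supp\mu$ and $\mathcal D=\mathcal X\times\mathcal Y$ are used in the literature. Throughout, $m\ge2$ is an upper bound on $|\mathcal X|$ and $|\mathcal Y|$. Logarithms are natural unless stated otherwise, and $h$ is the binary entropy function.

\begin{definition}[Protocol]
In an $r$-message protocol the parties speak alternately, and either may start. Each message takes finitely many values, and its distribution depends on the sender's input and on the earlier messages. The protocol computes $f$ if, for all inputs in $\mathcal D$, the transcript $\Pi=(M_1,\ldots,M_r)$ determines the value of $f$. Its cost is
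$$I(X;\Pi|Y)+I(Y;\Pi|X).$$
\end{definition}

\begin{definition}[Information Complexity]
For $r\ge2$, $\IC_r$ is the infimum of the cost over $r$-message protocols that compute $f$, and $\IC=\lim_r\IC_r$. We denote by $r(m,\varepsilon)$ the least $r$ such that $\IC_r\le\IC+\varepsilon$ for all instances with alphabets of size at most $m$.
\end{definition}

Shared randomness does not change these quantities, since it can be fixed to a favorable value.

\begin{notation}
A \emph{state} is a pair $(a,b)$ of nonzero nonnegative vectors indexed by $\mathcal X$ and $\mathcal Y$. It is \emph{positive} if all entries are positive. Products and exponentials of vectors are taken entrywise, and $\one$ is the all-one vector. We write
$$w(a,b)=\sum_{x,y}\mu(x,y)a(x)b(y),\qquad g(a,b)=w(a,b)\big[H(X'|Y')+H(Y'|X')\big],$$
where $(X',Y')$ has distribution $\mu(x,y)a(x)b(y)/w(a,b)$, and $g=0$ if $w=0$. A function of $(a,b)$ is \emph{homogeneous} if it is positively homogeneous of degree one in each argument.
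\end{notation}

The function $g$ is continuous and homogeneous, and $0\le g\le 2w\log m$.

\begin{definition}[Splitting Tree]
A splitting tree is a finite rooted tree labeled by states, in which the children of each internal node $(a,b)$ are either $(a_1,b),\ldots,(a_k,b)$ with $\sum_ja_j=a$, or $(a,b_1),\ldots,(a,b_k)$ with $\sum_jb_j=b$. A state is \emph{terminal} if $f$ is constant on $(\supp a\times\supp b)\cap\mathcal D$. A tree is \emph{complete} if its leaves are terminal, and its \emph{value} is the sum of $g$ over its leaves.

For $r\ge2$, $\Phi_r(a,b)$ is the supremum of the values of complete trees with root $(a,b)$ and depth at most $r$. We set $\Phi_\infty=\sup_r\Phi_r$.
\end{definition}

Every state has a complete tree of depth two, obtained by splitting both vectors into their coordinates. Since $w$ is bilinear, $0\le\Phi_r\le2w\log m$.

Claim a. below is the usual description of protocols \cite{MI2,BGPW}, with correctness expressed by support sets as in \cite{ST}. Claim b. is the consequence of that criterion which we need.

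\begin{lemma}\label{lem:tree}
\leavevmode
\begin{itemize}
\item[a.] $\IC_r=H(X|Y)+H(Y|X)-\Phi_r(\one,\one)$.
\item[b.] Let $(\alpha,\beta)$ be positive. Replacing every label $(a',b')$ by $(a'\alpha,b'\beta)$ is a bijection from the complete trees with root $(a,b)$ to those with root $(a\alpha,b\beta)$.
\end{itemize}
\end{lemma}

\section{Results}\label{sec:results}

\subsection{Upper Bound}

\begin{theorem}[Rate of Convergence]\label{th:upper}
For every instance and every $r\ge2$,
$$\IC_r-\IC\le1200\,m\log m\cdot\frac{\log r}{r}.$$
Hence, for $0<\varepsilon\le1$,
$$r(m,\varepsilon)=O\Big(\frac{m\log m}{\varepsilon}\log\frac m\varepsilon\Big).$$
\end{theorem}

The bound is uniform in $\mu$, which may have zero or arbitrarily small entries. We have not optimized the constant.

\subsection{Lower Bound}

The nearly linear dependence on $m$ cannot be avoided.

\begin{theorem}[Dependence on the Alphabets]\label{th:lower}
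For every $\gamma\in(0,1)$ there is $\varepsilon>0$ with the following property. For all large $m$ there are $\mu$ and $f$, on alphabets of size at most $m$, such that for every choice of $\mathcal D$,
$$\IC_r-\IC\ge\varepsilon\qquad\text{whenever } 2\le r\le m^{1-\gamma}.$$
\end{theorem}

Theorems~\ref{th:upper} and~\ref{th:lower} together give
$$\lim_{\varepsilon\to0}\liminf_{m\to\infty}\frac{\log r(m,\varepsilon)}{\log m}
=\lim_{\varepsilon\to0}\limsup_{m\to\infty}\frac{\log r(m,\varepsilon)}{\log m}=1.$$
The instance behind Theorem~\ref{th:lower} is the following.

\begin{example}\label{ex:auction}
Let $\mathcal X=\mathcal Y=\{0,\ldots,2^k-1\}\cup\{\infty\}$. The function $f(x,y)$ reports $\min(x,y)$ and whether $x\le y$.

To define $\mu$, choose $j$ uniformly in $\{1,\ldots,k\}$. Let $U<V$ be $k$-bit integers whose first $j-1$ bits are common and uniform, whose $j$th bits are $0$ and $1$ respectively, and whose remaining bits are independent and uniform. A uniformly chosen party receives $U$. The other receives $V$ or $\infty$, with probability $1/2$ each.

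Write $F=f(X,Y)$. By the chain rule, a protocol that computes $f$ has cost
\begin{equation}\label{eq:leak}
H(F|X)+H(F|Y)+I(X;\Pi|Y,F)+I(Y;\Pi|X,F).
\end{equation}
In the ascending auction, for $z=0,1,\ldots,2^k-1$, Alice and then Bob say whether their input is $z$, and they stop at the first yes. This protocol is correct on all inputs and its transcript is a function of $F$. Therefore $\IC=H(F|X)+H(F|Y)$.
\end{example}

That perfectly private computation can require many messages is due to Kushilevitz \cite{Kus}, and tradeoffs between privacy and communication for this auction are proved in \cite{Ada}. Theorem~\ref{th:lower} allows randomized messages of any length and a constant amount of leakage. The use of pairs at all distance scales follows the construction of depth-robust graphs in \cite{EGS}.

\subsection{Computing Many Instances}

Let $(X_i,Y_i)$, $1\le i\le n$, be independent with distribution $\mu$. Consider deterministic protocols that exchange bits, in which the past bits determine who speaks next and the number of alternations is unrestricted. At the end each party computes an output from its own input and the transcript. Let $K_n(\rho)$ be the least worst-case number of bits for which both outputs equal $(f(X_i,Y_i))_{i\le n}$ with probability at least $1-\rho$.

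\begin{theorem}[Order of the Second Term]\label{th:amortized}
Let $\mathcal D=\supp\mu$ and $0<\rho<1$. There is a constant $c$, depending on $f$, $\mu$, and $\rho$, such that for all large $n$,
$$-c\sqrt n\log n\le K_n(\rho)\log2-n\,\IC\le c\sqrt n\log^2n.$$
\end{theorem}

The main part is the upper bound, which relies on Theorem~\ref{th:upper}. The lower bound is a quantitative form of the change-of-measure argument of \cite{TW}; see also \cite{Wat}.

\begin{example}
Let $Y$ be constant, let $X$ be a biased bit, and let $f(x,y)=x$. This is lossless source coding, and $\IC=H(X)$. For $\rho\ne1/2$, Strassen's expansion \cite{Str} gives $|K_n(\rho)\log2-nH(X)|=\Theta(\sqrt n)$. The difference is positive for $\rho<1/2$ and negative for $\rho>1/2$. Hence the exponent $1/2$ is optimal on both sides of Theorem~\ref{th:amortized}.
\end{example}

\section{Analysis}\label{sec:analysis}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:tree}]
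Label a partial transcript by $(a,b)$, where $a(x)$ is the product of the probabilities of Alice's messages on input $x$, and $b(y)$ is defined likewise. Discard the nodes with $a=0$ or $b=0$. This gives a splitting tree with root $(\one,\one)$.

Conversely, a splitting tree defines a protocol. At a node where $a$ is split, Alice moves to the $j$th child with probability $a_j(x)/a(x)$, and Bob acts similarly. Consecutive moves of one party form a single message.

In both directions, the node $(a,b)$ is reached on input $(x,y)$ with probability $a(x)b(y)$. So the protocol computes $f$ if and only if the leaves are terminal, and the value of the tree is $H(X|Y,\Pi)+H(Y|X,\Pi)$. This proves Claim a. Claim b. holds because multiplication by a positive vector is linear, invertible, and preserves supports.
\end{IEEEproof}

To prove Theorem~\ref{th:upper} we need three further objects.

First, for $t\ge2$ let $\Phi_t^X(a,b)$ be the supremum of $\sum_j\Phi_t(a_j,b)$ over all finite splittings $a=\sum_ja_j$. Define $\Phi^Y_t$ by splitting $b$ instead. The function $\Phi_t^X$ is homogeneous and superadditive in $a$, hence concave in $a$, and
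\begin{equation}\label{eq:sandwich}
\Phi_t\le\Phi_t^X\le\Phi_{t+1}.
\end{equation}
The same holds for $\Phi_t^Y$ with respect to $b$. By Claim b. of Lemma~\ref{lem:tree}, on positive states all these functions are suprema of continuous functions, so they are measurable.

Second, fix $\delta\in(0,1]$. Let $\xi(x)$ and $\zeta(y)$ be independent Gaussian variables with mean $-\delta^2/2$ and variance $\delta^2$, so that $\E e^{\xi}=\one$ and $\E e^\zeta=\one$. The operator
$$(S\Psi)(a,b)=\E\,\Psi(ae^\xi,be^\zeta)$$
averages a function over copies of $(a,b)$ that have the same support.

Third, fix a list $\mathcal P$ of $m$ pairs $(x,y)$ in which every element of $\mathcal X$ and every element of $\mathcal Y$ occurs. On positive states define the homogeneous function
$$B(a,b)=w(a,b)\sum_{(x,y)\in\mathcal P}\log\frac{w(a,b)}{a(x)b(y)}.$$

\begin{lemma}\label{lem:smooth}
\leavevmode
\begin{itemize}
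\item[a.] $Sg\ge g-\delta^2w$ on all states.
\item[b.] $S\Phi_t\le\Phi_{t+2}$ on positive states.
\item[c.] Let $\Psi,\Psi^X,\Psi^Y$ be measurable homogeneous functions on positive states, bounded in absolute value by a multiple of $w$. Suppose that $\Psi^X$ is concave in $a$, that $\Psi^Y$ is concave in $b$, and that both lie between $\Psi$ and $\Psi+\kappa w$. Then $S\Psi-7\kappa\delta^{-2}B$ is concave in $a$ and concave in $b$.
\end{itemize}
\end{lemma}

\begin{IEEEproof}
a. Let $\nu(x,y)=\mu(x,y)a(x)b(y)$ and $\phi(t)=t\log t$. The part of $g(ae^\xi,be^\zeta)$ that comes from $H(X'|Y')$ is
$$\sum_ye^{\zeta(y)}\Big[\phi\Big(\sum_x\nu(x,y)e^{\xi(x)}\Big)-\sum_x\phi\big(\nu(x,y)e^{\xi(x)}\big)\Big].$$
The factor $e^{\zeta(y)}$ averages to one. By Jensen's inequality, the first term in brackets has mean at least $\phi(\sum_x\nu(x,y))$. Also $\E\phi(te^{\xi(x)})=\phi(t)+t\delta^2/2$. So this part decreases by at most $\delta^2w/2$ in expectation. The other part is symmetric.

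b. By \eqref{eq:sandwich} and Jensen's inequality, $\E_\xi\Phi_t(ae^\xi,b')\le\Phi_t^X(a,b')\le\Phi_{t+1}(a,b')$ for every positive $b'$. Take $b'=be^\zeta$ and repeat the argument for $\zeta$.

c. By symmetry we treat $a$ only. Let $R=\Psi^X-\Psi$, so that $0\le R\le\kappa w$. Since $S\Psi^X$ is concave in $a$, it suffices to show that $SR+7\kappa\delta^{-2}B$ is convex in $a$. Fix $b$. By homogeneity it is enough to prove convexity on the slice $w(a,b)=1$.

A line in this slice through $a$ can be written as $a_s=a(\one+su)$. Along it,
$$\frac{d^2}{ds^2}B(a_s,b)\Big|_{s=0}=\sum_{(x,y)\in\mathcal P}u(x)^2\ge\|u\|^2,$$
where the norm is Euclidean.

Write $\xi=\delta Z-(\delta^2/2)\one$ with $Z$ standard Gaussian, and let $\theta_s=\log(\one+su)$. Shifting the Gaussian density gives
$$(SR)(a_s,b)=\E\big[R(ae^\xi,be^\zeta)\Lambda_s\big],\qquad
\Lambda_s=\exp\Big(\frac{\langle\theta_s,Z\rangle}{\delta}-\frac{\|\theta_s\|^2}{2\delta^2}\Big).$$
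Since $0\le R\le\kappa w$, this expression is smooth in $s$ and can be differentiated under the expectation. At $s=0$,
$$\frac{d^2\Lambda_s}{ds^2}=\frac{\langle u,Z\rangle^2-\|u\|^2}{\delta^2}-\frac1\delta\sum_xu(x)^2Z(x),$$
whose $L^2$ norm is at most $(\sqrt2+1)\|u\|^2/\delta^2$.

The variable $w(ae^\xi,be^\zeta)$ is a convex combination of the variables $e^{\xi(x)+\zeta(y)}$, each of $L^2$ norm $e^{\delta^2}\le e$. By the Cauchy--Schwarz inequality,
$$\Big|\frac{d^2}{ds^2}(SR)(a_s,b)\Big|_{s=0}\Big|\le e(\sqrt2+1)\frac{\kappa\|u\|^2}{\delta^2}\le\frac{7\kappa\|u\|^2}{\delta^2}.$$
The claim follows.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:upper}]
Let $e_r$ be the supremum of $\IC_r-\IC$ over all instances with alphabets of size at most $m$. It is nonincreasing in $r$ and at most $2\log m$. Put $\lambda_r=m\log r/r$. We first show that for $r\ge\max(m,4)$ and $\delta\in(0,1]$,
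\begin{equation}\label{eq:rec}
e_{2r+1}\le2\lambda_r+\delta^2+\frac{28\lambda_re_r}{\delta^2}.
\end{equation}

Fix an instance. For a positive state, Claim b. of Lemma~\ref{lem:tree} shows that $\Phi_t(a,b)/w(a,b)$ is the value of $\Phi_t(\one,\one)$ for the distribution $\mu ab/w(a,b)$. By Claim a.,
\begin{equation}\label{eq:uniform}
\Phi_\infty-\Phi_r\le e_rw\quad\text{on positive states.}
\end{equation}
Let
$$\Psi=\frac1r\sum_{t=r}^{2r-1}\Phi_t,$$
and let $\Psi^X$ and $\Psi^Y$ be the same averages of $\Phi_t^X$ and $\Phi_t^Y$. By \eqref{eq:sandwich} and \eqref{eq:uniform},
$$0\le\Psi^X-\Psi\le\frac{\Phi_{2r}-\Phi_r}{r}\le\frac{e_r}{r}\,w,$$
and likewise for $\Psi^Y$. By Claim c. of Lemma~\ref{lem:smooth}, the function
$$G=S\Psi-\frac{7e_r}{r\delta^2}B$$
is concave in each argument. It is homogeneous, so it is also superadditive in each argument. Since $B(\one,\one)=0$, Claim b. of the same lemma gives
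\begin{equation}\label{eq:root}
G(\one,\one)\le\Phi_{2r+1}(\one,\one).
\end{equation}

Now take any complete tree with root $(\one,\one)$, of any depth, and let $v\le2\log m$ be its value. To make its states positive, let $\eta=1/r$ and replace every label $(a,b)$ by $(a^\circ,b^\circ)$, where
$$a^\circ=(1-\eta)a+\eta\bar a\one,$$
$\bar a$ is the average of the entries of $a$, and $b^\circ$ is defined likewise. This map is linear and fixes $\one$, so the result is again a splitting tree with root $(\one,\one)$. Therefore
\begin{equation}\label{eq:super}
G(\one,\one)\ge\sum_{\text{leaves}}G(a^\circ,b^\circ),\qquad
\sum_{\text{leaves}}w(a^\circ,b^\circ)=\sum_{\text{leaves}}w(a,b)=1.
\end{equation}

We bound the two terms of $G$ at a leaf. The entries of $a^\circ$ lie between $\eta\bar a$ and $m\bar a$, and similarly for $b^\circ$. Since $w(a^\circ,b^\circ)\le\max a^\circ\max b^\circ$ and $m\le r$,
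\begin{equation}\label{eq:barrier}
B(a^\circ,b^\circ)\le2m\log(m/\eta)\,w(a^\circ,b^\circ)\le4m\log r\;w(a^\circ,b^\circ).
\end{equation}
From $(a^\circ e^\xi,b^\circ e^\zeta)$, two splittings isolate the state $((1-\eta)ae^\xi,(1-\eta)be^\zeta)$. This state has the support of $(a,b)$, so it is terminal. The remaining pieces can be completed in two more levels, with nonnegative value. As $\Psi\ge\Phi_4$, Claim a. of Lemma~\ref{lem:smooth} yields
\begin{equation}\label{eq:leaf}
(S\Psi)(a^\circ,b^\circ)\ge(1-\eta)^2\big[g(a,b)-\delta^2w(a,b)\big].
\end{equation}
Combining \eqref{eq:root}--\eqref{eq:leaf} gives
$$\Phi_{2r+1}(\one,\one)\ge v-2\eta v-\delta^2-\frac{28\lambda_re_r}{\delta^2}.$$
Here $2\eta v\le4\log m/r\le2\lambda_r$. Taking the supremum over trees and then over instances proves \eqref{eq:rec}.

Let $C=1200\log m$, so that $C>800$. We prove $e_s\le C\lambda_s$ by induction on $s\ge2$. If $\lambda_s\ge1/600$, this follows from $e_s\le2\log m$. Otherwise $s>600m\log s$. Then $r=\lfloor(s-1)/2\rfloor$ satisfies $r\ge\max(m,4)$ and $\lambda_r\le2.5\lambda_s<1/150$. Taking $\delta^2=150\lambda_r$ in \eqref{eq:rec} and using $e_r\le C\lambda_r$, we get
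$$e_s\le e_{2r+1}\le\Big(152+\frac{28}{150}C\Big)\lambda_r\le0.4\,C\lambda_r\le C\lambda_s.$$
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:lower}]
Take Example~\ref{ex:auction} with $k=\lfloor\log_2(m-1)\rfloor$. Suppose that an $r$-message protocol computes $f$ with cost at most $\IC+\varepsilon$. Let $P_{x,y}$ be the distribution of its transcript on input $(x,y)$, and let $d$ denote total variation distance.

With probability $1/2$ Bob holds $U$, and this event is determined by $F$. Let $Q_u$ be the distribution of the transcript given this event and $U=u$. By \eqref{eq:leak} and Pinsker's inequality,
$$\varepsilon\ge I(X;\Pi|Y,F)\ge\tfrac12\E\big[d(P_{\infty,U},Q_U)^2+d(P_{V,U},Q_U)^2\big]\ge\tfrac14\E\,d(P_{\infty,U},P_{V,U})^2.$$
Hence
\begin{equation}\label{eq:tv}
\E\,d(P_{\infty,U},P_{V,U})\le2\sqrt\varepsilon.
\end{equation}

Run the protocol on the input $(\infty,\infty)$, independently of $(U,V)$. This gives a random path in its splitting tree; correctness on this input is not needed. For a $k$-bit integer $z$, let $T_X(z)$ be the first depth on the path at which $a(z)\le a(\infty)/2$, or $r+1$ if there is none. Define $T_Y(z)$ from $b$ in the same way.

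Fix $u<v<2^k-1$ and consider the event $T_X(v)\le T_Y(u)$. The two times cannot both be $r+1$. Otherwise the leaf would be reachable from both $(v,\infty)$ and $(\infty,u)$, which lie in $\supp\mu$ and have different values of $f$. Nor can they share a smaller value, since each step changes only one of the two vectors.

So on this event the path has a node at depth $T_X(v)$, where $a(v)\le a(\infty)/2$ and $b(u)>b(\infty)/2$. Let $\mathcal N$ be the set of nodes that arise in this way. No node of $\mathcal N$ is an ancestor of another. Therefore
$$d(P_{\infty,u},P_{v,u})\ge\sum_{\mathcal N}\big(a(\infty)-a(v)\big)b(u)\ge\frac14\sum_{\mathcal N}a(\infty)b(\infty)=\frac14P\big(T_X(v)\le T_Y(u)\big).$$
This bound and \eqref{eq:tv} also hold with the parties exchanged.

Let $T=\min(T_X,T_Y)$. If $T_Y(U)<T_X(V)$ and $T_X(U)<T_Y(V)$, then $T(U)<T(V)$. Since $P(V=2^k-1)=2^{1-k}$, we can fix a path for which
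\begin{equation}\label{eq:order}
P\big(T(U)\ge T(V)\big)\le p,\qquad\text{where } p=16\sqrt\varepsilon+2^{1-k}.
\end{equation}

It remains to show that such a function $T$ takes many values. Given $j$ and the common prefix of $U$ and $V$, the variables $T(U)$ and $T(V)$ are independent. Let $P_0$ and $P_1$ be their conditional distributions, and let $\omega=\sum_t\min(P_0(t),P_1(t))$. The conditional probability that $T(U)\ge T(V)$ is at least $\omega^2/2$. So \eqref{eq:order} gives $\E\,\omega/2\le\sqrt{p/2}$.

Let $Z=(Z_1,\ldots,Z_k)$ be a uniform $k$-bit integer. Given its first $j-1$ bits, $Z_j$ can be guessed from $T(Z)$ with error probability $\omega/2$. By the inequalities of Fano and Jensen, for $p\le1/2$,
$$\log(r+1)\ge I(Z;T(Z))=\sum_{j=1}^k\big[\log2-H(Z_j|Z^{j-1},T(Z))\big]\ge k\Big[\log2-h\big(\sqrt{p/2}\big)\Big].$$
For small $\varepsilon$ and large $k$, the last bracket is at least $(1-\gamma/2)\log2$. Since $2^k\ge m/2$, we get $r>m^{1-\gamma}$ for large $m$.
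\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:amortized}]
Implied constants may depend on $f$, $\mu$, and $\rho$, but not on the protocols considered.

\emph{Achievability.} In this part information is measured in bits. We build a scheme with shared randomness whose error probability is $o(1)$. It is stopped if it exceeds the claimed length, and the randomness is then fixed to a favorable value. Let $L=\lceil4\log_2n\rceil$.

\emph{1) Simulating one message.} Consider $\ell\le n$ independent copies of a protocol with $r\le n$ messages. Let $I_t=I(M_t;X|Y,M^{t-1})$ if Alice sends $M_t$, and $I_t=I(M_t;Y|X,M^{t-1})$ otherwise. Alice's terms add up to $I(X;\Pi|Y)$, and Bob's to $I(Y;\Pi|X)$.

Suppose the first $t-1$ messages of all copies are known to both parties, and Alice speaks next. The vector of her $\ell$ messages lies in a finite set $\mathcal A$. Its conditional distribution is $p$ given what Alice knows, and $q$ given what Bob knows.

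We use the sampling method of \cite{BR}. The parties share $\lceil3|\mathcal A|\log n\rceil$ independent uniform points $(A_j,U_j)$ of $\mathcal A\times[0,1]$, each carrying an independent random string of hash bits. Alice selects the first $j$ with $U_j\le p(A_j)$. It exists except with probability at most $n^{-3}$, and then $A_j$ has distribution $p$. Put $\imath_t=\log_2(p(A_j)/q(A_j))$.

After receiving the first $s+L$ hash bits of this point, Bob performs the \emph{test at level $s$}. He looks for a point with the same hash bits and with $U_{j'}\le2^sq(A_{j'})$. Alice's point passes if $s\ge\imath_t$. The expected number of other points that pass is $O(2^{-L}\log n)$. We shall use $O(n)$ tests in total, so with probability $1-o(1)$ no wrong point is ever accepted.

By Lemma~\ref{lem:conc} in the Appendix, with probability $1-o(1)$ we also have, for all $t$,
\begin{equation}\label{eq:window}
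\imath_t\ge-L,\qquad|\imath_t-\ell I_t|\le\Delta_t,\qquad\text{where }\Delta_t=c_0\big(\sqrt{\ell I_t}\log n+\log^2n\big).
\end{equation}

\emph{2) The fixed-length scheme.} For each $t$, use a single test, at the least multiple of $L$ that exceeds $\ell I_t+\Delta_t$. The order of speaking is then fixed in advance, and every transmission consists of $L$-bit words. By the Cauchy--Schwarz inequality, the total length is
\begin{equation}\label{eq:fixed}
\ell\sum_tI_t+O\big(\sqrt{\ell r}\log n+r\log^2n\big).
\end{equation}

Suppose first that there are protocols computing $f$ whose costs tend to $\IC$ and for which $I(Y;\Pi|X)\to0$. Let Alice generate the whole of $\Pi$ from its conditional distribution given $X$. The divergence of the original joint distribution from the new one is $I(Y;\Pi|X)$. Lemma~\ref{lem:repair} in the Appendix then gives $\IC_4=\IC$. Applying \eqref{eq:fixed} to a four-message protocol of cost at most $\IC+1/n$ proves the bound in this case. The same holds with the parties exchanged.

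We may therefore assume that there is $\beta>0$ such that every protocol computing $f$ with cost at most $\IC+\beta$ satisfies
\begin{equation}\label{eq:both}
I(X;\Pi|Y)\ge\beta,\qquad I(Y;\Pi|X)\ge\beta.
\end{equation}

\emph{3) The main block.} Set aside two blocks of $n'$ instances each, with $n'$ chosen below. For the remaining $\ell$ instances, use a protocol with $r=\lceil\sqrt n\rceil$ messages and cost $\IC+O(\log n/\sqrt n)$. It exists by Theorem~\ref{th:upper}.

For message $t$, start at level $\max(0,\lfloor\ell I_t-\Delta_t\rfloor)$. After each test the receiver replies ``stop'' if a point has passed, and ``continue'' otherwise. In the second case the sender supplies $L$ more hash bits. Under \eqref{eq:window}, message $t$ uses at most $\imath_t+3L$ hash bits.

The sum $\sum_t\imath_t$ consists of $\ell$ independent copies of
$$\log_2\frac{P(X|Y,\Pi)}{P(X|Y)}+\log_2\frac{P(Y|X,\Pi)}{P(Y|X)}.$$
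The mean of this variable is the cost, and its second moment is bounded in terms of $m$. By Chebyshev's inequality, with probability $1-o(1)$ the number of hash bits is at most $\ell\,\IC+O(\sqrt n\log n)$. Under \eqref{eq:window}, the number of replies is at most
$$W=\Big\lceil\sum_t\Big(\frac{2\Delta_t+1}{L}+2\Big)\Big\rceil=O\big(\sqrt{nr}+r\log n\big)=O(n^{3/4}).$$

\emph{4) Sending the replies.} One bit per reply would be too much. Instead we let the two other blocks carry the replies. Choose $n'=\Theta(n^{3/4}\log n)$ with $n'\beta\ge WL$. Each of the two blocks is handled by the fixed-length scheme, for a protocol with $r'=\lceil(n')^{1/3}\rceil$ messages and cost $\IC+O(\log n/r')$. By \eqref{eq:fixed}, each block uses
$$n'\,\IC+O\big((n')^{2/3}\log n\big)=n'\,\IC+O(\sqrt n\log^2n)$$
bits. By \eqref{eq:both}, for large $n$ each party sends at least $W$ words in each block. Add a fresh shared uniform word, modulo two, to each of these words. With probability $1-o(1)$, none of the resulting words is zero.

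When Bob has to reply in the main block, the parties advance the first auxiliary block up to Bob's next word. To say ``continue,'' he sends that word. To say ``stop,'' he sends the zero word and keeps the true word for later. Alice replies in the same way, using the second auxiliary block. When the main block ends, the parties finish both auxiliary blocks.

The bits exchanged always determine who speaks next. A reply ``continue'' costs nothing extra, and the $r$ replies ``stop'' cost $rL=O(\sqrt n\log n)$ bits. The total length is $n\,\IC+O(\sqrt n\log^2n)$.

\emph{Converse.} We return to natural logarithms. Take a protocol with $K=K_n(\rho)$ bits, and condition the inputs $(\bX,\bY)$ on the event that both outputs are correct. All information quantities below refer to this conditional distribution, unless they carry the subscript $\mu$. Its divergence from $\mu^n$ is at most $c_1=-\log(1-\rho)$.

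Write the transcript as a sequence $M=(M_t)$ of alternating, possibly empty, messages. Each is a function of the sender's input and the earlier messages. The chain rule gives $K\log 2\ge H(M)\ge H(M|\bY)+H(M|\bX)$. Append Alice's output to $M$ as a last message. It equals Bob's output, so the two conditional entropies do not change. Thus
\begin{equation}\label{eq:K}
K\log2\ge I(\bX;M|\bY)+I(\bY;M|\bX).
\end{equation}

Let $J$ be an independent uniform index in $\{1,\ldots,n\}$, and let $R=(J,X^{J-1},Y_{J+1}^n)$. The divergence of the distribution of $(X_J,Y_J)$ from $\mu$ is at most $c_1/n$. By Pinsker's inequality, $\sigma=\E[-\log\mu(X_J|Y_J)]$ equals $H_\mu(X|Y)+O(n^{-1/2})$. Moreover,
\begin{gather}
n\sigma-c_1\le H(\bX|\bY)\le nH(X_J|Y_J,R)\le nH(X_J|Y_J)\le n\sigma,\label{eq:chain1}\\
H(\bX|\bY,M)\le nH(X_J|Y_J,R,M).\label{eq:chain2}
\end{gather}
The first inequality holds because $n\sigma-H(\bX|\bY)$ is a conditional divergence from $\mu^n$, and so is at most $c_1$. The same relations hold with $X$ and $Y$ exchanged. In particular, $I(R;Y_J|X_J)\le c_1/n$.

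Put $p_t=I(M_t;X_J|Y_J,R,M^{t-1})$ and $q_t=I(M_t;Y_J|X_J,R,M^{t-1})$. Telescoping $H(X^j,Y_{j+1}^n|M^t)$ over $j$ gives
$$H(\bX|M^t)-H(\bY|M^t)=n\big[H(X_J|R,M^t)-H(Y_J|R,M^t)\big].$$
If Alice sends $M_t$, the difference of these identities for $t-1$ and $t$ reads $I(M_t;\bX|\bY,M^{t-1})=n(p_t-q_t)$. Hence
$$I(M;\bX|\bY)=n\sum_{t\text{ of Alice}}(p_t-q_t).$$
On the other hand, \eqref{eq:chain1} and \eqref{eq:chain2} give $n\sum_tp_t\le I(M;\bX|\bY)+c_1$. Therefore
\begin{equation}\label{eq:markov}
\sum_{t\text{ of Alice}}q_t+\sum_{t\text{ of Bob}}p_t\le\frac{c_1}{n}.
\end{equation}

Define a protocol for a single input $(x,y)$ drawn from $\mu$. Alice first sends $R$, drawn from its conditional distribution given $X_J=x$. Each $M_t$ is then drawn from its conditional distribution given $R$, $M^{t-1}$, and the sender's coordinate $X_J=x$ or $Y_J=y$. Undefined conditional distributions are chosen arbitrarily.

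Let $Q$ be the joint distribution of the inputs and the transcript of this protocol, and let $P$ be that of $(X_J,Y_J,R,M)$. By the chain rule, $D(P\|Q)$ is the sum of the divergence of the inputs, of $I(R;Y_J|X_J)$, and of the left side of \eqref{eq:markov}. So $D(P\|Q)\le3c_1/n$. Under $P$, the pair $(R,M)$ determines $f(X_J,Y_J)$. Lemma~\ref{lem:repair} gives
$$\IC\le H_\mu(X|Y)+H_\mu(Y|X)-H(X_J|Y_J,R,M)-H(Y_J|X_J,R,M)+O\Big(\frac{\log n}{\sqrt n}\Big).$$
By \eqref{eq:K}, \eqref{eq:chain1}, and \eqref{eq:chain2}, the right side is at most $(K\log2)/n+O(\log n/\sqrt n)$.
\end{IEEEproof}

\appendix

The first lemma turns a nearly correct protocol into a correct one by trimming its support sets. Completion arguments of this kind appear in \cite{BGPW,DFHL}.

\begin{lemma}\label{lem:repair}
Let $\mathcal D=\supp\mu$. Let $Q$ be the distribution of $(X,Y,\Pi)$ for a $k$-message protocol with inputs drawn from $\mu$. Let $P$ be a distribution of the same triple under which $f(X,Y)$ is a function of $\Pi$. If $D(P\|Q)\le\theta$ with $0<\theta\le1/2$, then
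$$\IC_{k+3}\le H_\mu(X|Y)+H_\mu(Y|X)-H_P(X|Y,\Pi)-H_P(Y|X,\Pi)+O\big(\sqrt\theta\log(1/\theta)\big).$$
The implied constant depends only on $\mu$ and $m$.
\end{lemma}

\begin{IEEEproof}
Let $f(X,Y)=\varphi(\Pi)$ under $P$. By data processing, this equality has probability at least $e^{-\theta}\ge1-\theta$ under $Q$.

Consider a leaf $(a,b)$ and a pair $(x,y)\in\supp\mu$ for which the output $\varphi$ at this leaf is wrong. At this leaf, mark $x$ if $a(x)\max b\le b(y)\max a$, and mark $y$ otherwise. The probability that the leaf is reached and that the marked symbol is its party's input is at most
$$\min\{a(x)\max b,\;b(y)\max a\}\le\sqrt{a(x)b(y)}\,\sqrt{\max a\max b}.$$
For fixed $(x,y)$, the sum of $a(x)b(y)$ over the leaves with a wrong output is at most $\theta/\mu(x,y)$. The sum of $\max a\max b$ over all leaves is at most $m^2$, because $\sum_{\text{leaves}}a(x')b(y')=1$ for every pair $(x',y')$. By the Cauchy--Schwarz inequality, the probability that some party's input is marked is $O(\sqrt\theta)$.

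Append three messages in which the parties say whether their inputs are marked and, if one is, reveal both inputs. The new protocol computes $f$ on $\supp\mu$. Identify each new transcript in which nothing is marked with the old one. The new joint distribution is then within total variation $O(\sqrt\theta)$ of $Q$, and hence of $P$ by Pinsker's inequality.

Finally, suppose $(X,Z)$ and $(X',Z')$ are coupled so that they differ with probability $\tau$, where $X$ and $X'$ take at most $m$ values. Conditioning on whether they differ gives $H(X|Z)\le h(\tau)+\tau\log m+H(X'|Z')$. Applying this to both conditional entropies proves the lemma.
\end{IEEEproof}

\begin{lemma}\label{lem:conc}
Consider $\ell\le n$ independent copies of a protocol, and let $I_t$, $\imath_t$, and $L$ be as in the proof of Theorem~\ref{th:amortized}. There is $c_0$, depending only on $m$, such that for each $t$ the inequalities \eqref{eq:window} fail with probability $O(n^{-2})$.
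\end{lemma}

\begin{IEEEproof}
Suppose Alice sends $M_t$. Then $\imath_t\log2$ is a sum of $\ell$ independent copies of
$$\Theta=\log\frac{P(M_t|X,M^{t-1})}{P(M_t|Y,M^{t-1})}=\log\frac{P(X|Y,M^t)}{P(X|Y,M^{t-1})}.$$
The first form gives $\E e^{-\Theta}\le1$, and so $P(\imath_t<-L)\le2^{-L}$. The second gives $\E e^{\Theta}\le m$.

Let $\tau=4\log n$. Then $P(|\Theta|>\tau)\le(m+1)n^{-4}$, and replacing $\Theta$ by zero on this event changes its mean by $O(n^{-3})$. The function $e^{-u}-1+u$ is nonnegative, and for $|u|\le\tau$ we have $u^2\le(\tau+2)(e^{-u}-1+u)$. So the truncated variable is bounded by $\tau$, and its second moment is at most $(\tau+2)\E\Theta=O(I_t\log n)$. Bernstein's inequality gives the second part of \eqref{eq:window}.
\end{IEEEproof}

\end{document}
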